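\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\uK}{\underline K}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Hom}{\operatorname{Hom}}
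\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\wh}{\widehat}
\newcommand{\CA}{$C^*$-algebra}

\title{Strict comparison and the classification of embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a unital pure \CA\ whose quasitraces are traces and whose nonzero quotients have tracial states. We classify the full unital homomorphisms from a separable nuclear \CA\ satisfying the UCT into $B$, up to approximate unitary equivalence, by total $K$-theory, traces and determinants. The algebra $B$ need not be $\cZ$-stable, nuclear or simple, and its trace simplex is arbitrary. For separable simple exact $B$ with traces, this classification holds for all matrix algebras over $B$ exactly when $B$ has strict comparison. Without the UCT, we show that every full unital homomorphism from a separable nuclear \CA\ into $B$ approximately commutes with a unital copy of the Jiang--Su algebra.
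\end{abstract}

\section{Introduction}

Let $A$ and $B$ be unital \CA s. Two unital homomorphisms $\phi,\psi:A\to B$ are \emph{approximately unitarily equivalent} if there are unitaries $u_n\in B$ with $u_n\psi(a)u_n^*\to\phi(a)$ for all $a\in A$. The isomorphism theorems of the Elliott program are deduced from descriptions of these equivalence classes in terms of $K$-theory and traces (see \cite{GLN}, for example). Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW} gave such a description for every separable nuclear $A$ satisfying the Universal Coefficient Theorem (UCT). In their theorem $B$ is simple, has strict comparison by traces, and absorbs the Jiang--Su algebra $\cZ$ tensorially.

Recall that a simple algebra $B$ has strict comparison by traces if $a$ is Cuntz below $b$ whenever $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$, where $d_\tau(a)=\lim_n\tau(a^{1/n})$. A \CA\ is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible. Every $\cZ$-stable \CA\ is pure (see \cite{Ror04}). Thiel \cite{Th} showed that a non-elementary simple \CA\ with strict comparison by traces is pure.

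H.~Lin \cite{Lin} proved that a finite separable simple pure \CA\ has tracial approximate oscillation zero and stable rank one. He then asked whether such an algebra is tracially approximately divisible, and whether it is $\cZ$-stable when it is nuclear. The second question belongs to the Toms--Winter conjecture and has now been answered positively (\cite{OAI1}, \cite{OAI2}, \cite{EHSSTW}). The first has a negative answer. Indeed, $C_r^*(\mathbb F_n)$ has strict comparison \cite{AGKP}, while the free group factors have no nontrivial central sequences. So a pure algebra need not have the central sequences on which the classification of embeddings has relied. We show that they are not needed.

Denote by $\cP$ the class of unital pure \CA s $B$ such that every bounded 2-quasitrace on $B$ is a trace and every nonzero quotient of $B$ has a tracial state. This class contains every unital simple exact infinite dimensional \CA\ with traces and strict comparison. It also contains every unital exact $\cZ$-stable \CA\ whose simple quotients are finite.

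A homomorphism is \emph{full} if it sends each nonzero element to an element lying in no proper ideal. For simple $B$, the full unital homomorphisms are the unital embeddings. Write $\uK$ for total $K$-theory and put
\[
H(B)=\Aff T(B)\big/\,\overline{\rho(K_0(B))},
\]
where $\rho$ is the pairing with traces. If $\phi,\psi:A\to B$ agree on $K_1$ and on traces, the de la Harpe--Skandalis determinant $\Delta$ gives a homomorphism
\[
R_{\phi,\psi}:K_1(A)\to H(B),\qquad [u]\mapsto\Delta(\phi(u)\psi(u)^*).
\]
It vanishes exactly when $\phi$ and $\psi$ agree on Hausdorffized algebraic $K_1$. Our main theorem is the following.

\begin{thm}\label{MT}
Let $A$ be a unital separable nuclear \CA\ satisfying the UCT, and let $B\in\cP$.

{\rm(1)} Two full unital homomorphisms $\phi,\psi:A\to B$ are approximately unitarily equivalent if and only if
\[
\uK(\phi)=\uK(\psi),\qquad \tau\circ\phi=\tau\circ\psi\ \text{ for all }\tau\in T(B),\qquad R_{\phi,\psi}=0.
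\]

{\rm(2)} Let $\kappa\in\Hom_\Lambda(\uK(A),\uK(B))$ satisfy $\kappa[1]=[1]$. Let $\gamma:T(B)\to T(A)$ be a continuous affine map whose values are faithful traces. Suppose that $\tau(\kappa(x))=\gamma(\tau)(x)$ for all $x\in K_0(A)$ and $\tau\in T(B)$. Then there is a full unital homomorphism $\psi:A\to B$ inducing $\kappa$ and $\gamma$.

{\rm(3)} Fix $\psi$ as in {\rm(2)}. As $\phi$ runs over the unital homomorphisms inducing $\kappa$ and $\gamma$, the map $R_{\phi,\psi}$ runs over exactly those homomorphisms $K_1(A)\to H(B)$ which vanish on torsion elements.
\end{thm}

For simple exact codomains the hypothesis is also necessary.

\begin{cor}\label{CM}
Let $B$ be a unital separable simple exact infinite dimensional \CA\ with $T(B)\neq\emptyset$. The following are equivalent.

{\rm(1)} $B$ has strict comparison.

{\rm(2)} The conclusions of Theorem \ref{MT} hold with $M_k(B)$ in place of $B$, for every $k\in\N$ and every $A$ as in that theorem.
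\end{cor}

The same method gives a positive form of Lin's first question, and this does not use the UCT. Put $B_\infty=\ell^\infty(B)/c_0(B)$.

\begin{thm}\label{MT2}
Let $A$ be a unital separable nuclear \CA, let $B\in\cP$, and let $\phi:A\to B$ be a full unital homomorphism. Then there is a unital homomorphism $\cZ\to B_\infty\cap\phi(A)'$.
\end{thm}

Thus every separable nuclear subalgebra of $C_r^*(\mathbb F_n)$ containing the unit approximately commutes with a copy of $\cZ$, although the whole algebra does not. The case where $A=B$ is simple is the unital finite case of the results of \cite{OAI1}, \cite{OAI2} and \cite{EHSSTW}. We do not use those results.

Let us describe the relation to earlier work. Robert \cite{Rob} treated codomains of stable rank one when the domain is an inductive limit of one-dimensional NCCW complexes with trivial $K_1$. For general codomains, even unital embeddings of $\cZ$ are not unique \cite{Pag}. We follow the strategy of Schafhauser \cite{Sch} and of \cite{CGSTW}: first classify maps into the tracial quotient $B^\infty$ of $B_\infty$, and then classify their lifts.

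In \cite{CGSTW}, $\cZ$-stability is essential at two points. One is a uniqueness theorem in $KK$-theory. There it was removed by Hua and White \cite{HW} for maps into II$_1$ factors, and by Szab\'o \cite{Sz} in general. The other is the classification of maps into $B^\infty$. If $B$ has a single trace, this is Connes' theorem. For many traces it was proved in \cite{CETW} with partitions of unity made of approximately central projections, which a pure algebra need not have.

Our main new step is Theorem \ref{Ttracial}, which classifies maps into $B^\infty$ for all $B\in\cP$. It starts from a version, for non-simple algebras, of Lin's theorem on tracial oscillation. The idea of using real rank zero of $B^\infty$ in place of central sequences comes from recent work on uniform property $\Gamma$ (\cite{Va}, \cite{OAI1}, \cite{EHSSTW}). Normalized sums of central limit type appear in \cite{OAI1}.

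Section 2 fixes notation and states the results that we quote. Section 3 studies projections in $B^\infty$, and Section 4 classifies homomorphisms into $B^\infty$. Section 5 deals with lifts to $B_\infty$. Section 6 contains the proofs of the three results above.

\section{Preliminaries}

\begin{df}
For $\ep>0$, let $f_\ep$ be the continuous function which is $0$ on $[0,\ep/2]$, is $1$ on $[\ep,\infty)$, and is linear in between. We write $\Her(b)$ for the hereditary subalgebra generated by $b$, $\lesssim$ for Cuntz subequivalence, and $\Cu(B)$ for the Cuntz semigroup. We use the following consequence of \cite[Proposition 2.4]{Ror92}. If $a\lesssim b$ and $c\in\Her((a-\delta)_+)_+$ for some $\delta>0$, then there is $x$ with
\begin{equation}\label{eR}
x^*x=c\quad\text{and}\quad xx^*\in\Her(b).
\end{equation}
\end{df}

\begin{df}
The semigroup $\Cu(B)$ is \emph{almost unperforated} if $(k+1)x\le ky$ implies $x\le y$. It is \emph{almost divisible} if, whenever $y'\ll y$ and $k\in\N$, there is $z$ with $kz\le y$ and $y'\le(k+1)z$.

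Let $B\in\cP$. Then $M_k(B)\in\cP$ for all $k$. Since nonzero quotients of $B$ have traces, a positive element $b$ is full if and only if $d_\tau(b)>0$ for all $\tau\in T(B)$. So a unital homomorphism $\phi$ into $B$ is full if and only if every $\tau\circ\phi$ is faithful. Almost unperforation now gives, for $a,b\in(B\otimes\cK)_+$,
\begin{equation}\label{eSC}
d_\tau(a)<d_\tau(b)\ \text{ for all }\tau\in T(B)\quad\Longrightarrow\quad a\lesssim b
\end{equation}
(see \cite[Proposition 3.2]{Ror04}). Traces are extended to matrices without normalization.
\end{df}

From here until the proof of Corollary \ref{CM}, $B$ is a fixed algebra in $\cP$ and $A$ is unital, separable and nuclear.

\begin{df}
A \emph{limit trace} on $B_\infty$ is a trace $(x_m)\mapsto\lim_{m\to\omega}\tau_m(x_m)$, where $\omega$ is a free ultrafilter and $\tau_m\in T(B)$. Let $\cT$ be the set of limit traces. Put $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ and $\|x\|_2=\sup_{\tau\in\cT}\|x\|_{2,\tau}$. The elements with $\|x\|_2=0$ form an ideal $J$, and we have the extension
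\[
0\longrightarrow J\stackrel{j}{\longrightarrow}B_\infty\stackrel{q}{\longrightarrow}B^\infty\longrightarrow0 .
\]
Limit traces are also regarded as traces on $B^\infty$.

Put $V=\ell^\infty(\Aff T(B))/c_0(\Aff T(B))$. A self-adjoint element $x$ of $B_\infty$ or $B^\infty$ defines $\wh x\in V$, where $\wh{x_m}(\tau)=\tau(x_m)$. By \cite{CP}, each $f\in\Aff T(B)$ comes from a self-adjoint element of $B$ whose norm is arbitrarily close to $\|f\|$. Hence each $f\in V$ with $0\le f\le1$ equals $\wh b$ for a positive contraction $b\in B^\infty$. We view elements of $V$ as functions on $\cT$.

Two homomorphisms $\phi,\psi$ from $A$ to $B_\infty$ or $B^\infty$ \emph{agree on traces} if $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in\cT$. We call $\phi$ \emph{tracially faithful} if $\inf_{\tau\in\cT}\tau(\phi(a))>0$ for every nonzero $a\in A_+$. By compactness of $T(B)$, a full homomorphism $A\to B\subset B_\infty$ is tracially faithful.
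\end{df}

\begin{NN}\label{Ndiag}
We often use the following \emph{diagonal argument}. Consider countably many conditions on an unknown $x$ in a fixed closed ball of $B^\infty$. Each condition has the form $\|P(x)\|_2\le r$ or $\sup_{\tau\in\cT}|\tau(P(x))|\le r$, where $P$ is a $*$-polynomial with coefficients in $B^\infty$, or a uniform limit of such polynomials on the ball. If any finitely many of the conditions can be satisfied up to an arbitrarily small error, then all of them can be satisfied exactly. Similarly, homomorphisms $A\to B_\infty$ which are approximately unitarily equivalent are unitarily equivalent.
\end{NN}

\begin{df}\label{Ddet}
For a unital algebra $D$, let $U(D)$ be the union of the unitary groups of the algebras $M_n(D)$, and let $U^0(D)$ be its identity component. Put $H_\infty=V/\rho(K_0(B_\infty))$, where $\rho[p]=\wh p$. By \cite{HS}, the formula
\[
\Delta(e^{2\pi ih_1}\cdots e^{2\pi ih_k})=\wh{h_1}+\cdots+\wh{h_k}
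\]
defines homomorphisms $\Delta:U^0(B)\to H(B)$ and $\Delta:U^0(B_\infty)\to H_\infty$. They are invariant under conjugation by arbitrary unitaries, and they vanish on commutators of arbitrary unitaries. The first is continuous for the quotient metric on $H(B)$, which is complete.

Let $\phi,\psi$ be unital homomorphisms from $A$ to $B$ or $B_\infty$ which agree on $K_1$ and on traces. Then $u\mapsto\Delta(\phi(u)\psi(u)^*)$ is a homomorphism on $U(A)$ which kills exponentials. So it induces a homomorphism $R_{\phi,\psi}$ on $K_1(A)$. One has $R_{\phi,\psi}+R_{\psi,\chi}=R_{\phi,\chi}$, and $R_{\phi,\psi}$ does not change when $\phi$ is conjugated by a unitary.
\end{df}

\begin{NN}\label{NKK}
For a possibly non-separable algebra $D$, we let $KK(A,D)$ be the direct limit of the groups $KK(A,D_0)$ over the separable subalgebras $D_0\subset D$. As $A$ is nuclear, every extension gives a six-term exact sequence in $KK(A,\cdot)$ \cite{Sk}.

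Suppose that $\phi,\psi:A\to E$ agree modulo an ideal $I$. They define a class $[\phi,\psi]\in KK(A,I)$ whose image in $KK(A,E)$ is $[\phi]-[\psi]$. One has $[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$, and the class does not change when $\phi$ is conjugated by a unitary in $1+I$. For unital maps, it sends $[u]\in K_1(A)$ to $[\phi(u)\psi(u)^*]\in K_1(I)$.

Total $K$-theory $\uK(D)$ consists of the groups $K_*(D)$ and $K_*(D;\Z/n)$. The group $\Hom_\Lambda$ consists of the graded homomorphisms which respect the coefficient maps and the Bockstein maps. If $A$ satisfies the UCT, then
\[
KK(A,D)\to\Hom_\Lambda(\uK(A),\uK(D))
\]
is onto \cite{DL}. This statement and the UCT hold for non-separable $D$ as well, because $\uK(A)$ is countable.

If $D$ is separable and $x$ lies in the kernel of this map, then $x$ is in the closure of zero. This means that there is $y\in KK(A,C(\overline\N,D))$, where $\overline\N=\N\cup\{\infty\}$, with $y(n)=0$ for $n\in\N$ and $y(\infty)=x$ (\cite[Theorems 3.5 and 4.1]{Dad}).
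\end{NN}

A homomorphism from $A$ to a unital algebra is \emph{unitizably full} if its unital extension to the forced unitization $A\oplus\C$ is full. Let $\pi:\cM(I)\to\cQ(I)$ be the quotient map from the multiplier algebra to the corona algebra. The next theorem collects what we need from $KK$-theory.

\begin{thm}\label{TKK}
Let $I$ be separable and stable, with $\Cu(I)$ almost unperforated.

{\rm(a)} A unitizably full homomorphism $A\to\cQ(I)$ whose class in ${\rm Ext}(A,I)$ is zero lifts to a homomorphism $A\to\cM(I)$.

Let $\psi:A\to\cM(I)$ be a homomorphism such that $\pi\psi$ is unitizably full.

{\rm(b)} Every element of $KK(A,I)$ equals $[\phi,\psi]$ for some homomorphism $\phi$ with $\pi\phi=\pi\psi$.

{\rm(c)} If $\pi\phi=\pi\psi$ and $[\phi,\psi]=0$, then there are unitaries $u_n\in1+I$ with $u_n\psi(a)u_n^*\to\phi(a)$ for all $a\in A$.

{\rm(d)} If $A$ satisfies the UCT, it suffices in {\rm(c)} that $[\phi,\psi]$ be zero on total $K$-theory.
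\end{thm}

\begin{proof}
An element of $\cM(I)$ which is full modulo $I$ is full. This is because $I$ is stable, so each $k\in I$ has $\|s^*ks\|<1$ for some isometry $s\in\cM(I)$.

The algebra $I$ has the corona factorization property \cite{OPR}. By the theorem of Elliott and Kucerovsky (\cite{EK}, \cite{Ga1}), unitizably full homomorphisms from $A$ to $\cM(I)$ or $\cQ(I)$ are therefore absorbing. Parts (a) and (b) are standard consequences of absorption; see \cite[Section 5]{CGSTW}. Part (c) follows from Szab\'o's theorem \cite{Sz}, which says that two absorbing representations forming a Cuntz pair with zero class are asymptotically unitarily equivalent by unitaries in $1+I$.

For (d), take $y$ as in \ref{NKK} with $y(\infty)=[\phi,\psi]$. The algebra $C(\overline\N,I)$ is an inductive limit of finite direct sums of copies of $I$, so it satisfies the hypotheses on $I$. Apply (b) to the constant extension $\Psi$ of $\psi$, and write $y=[\Phi,\Psi]$. The evaluations $\Phi_n$ agree with $\psi$ modulo $I$, and $\Phi_n(a)\to\Phi_\infty(a)$ in norm. Moreover $[\Phi_n,\psi]=0$ for $n\in\N$ and $[\Phi_\infty,\phi]=0$. Now apply (c) to each of these pairs.
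\end{proof}

Finally, we recall the approximation theorem of Hirshberg, Kirchberg and White.

\begin{thm}[{\cite[Theorem 1.4]{HKW}}]\label{THKW}
For every finite set $\cU\subset A$ and $\ep>0$, there are a finite dimensional \CA\ $F$, a completely positive contraction $\alpha:A\to F$, and a convex combination $\eta=\sum_{k=1}^N\lambda_k\eta_k$ of contractive order zero maps $\eta_k:F\to A$, such that $\|\eta\alpha(u)-u\|<\ep$ for all $u\in\cU$.
\end{thm}

\section{Projections in the tracial sequence algebra}

For simple $B$, real rank zero of $B^\infty$ follows from \cite{Lin} and \cite{FL}. We give a direct proof for all $B\in\cP$. As in \cite{Lin}, a hereditary subalgebra is exhausted by orthogonal elements of small oscillation.

\begin{lem}\label{Lrank}
Let $b\in B$ be a positive contraction and let $\ep>0$. There is a positive contraction $c\in\Her(b)$ such that
\[
\tau(b)-\ep<\tau(c^2)\quad\text{and}\quad d_\tau(c)\le\tau(b)\qquad\text{for all }\tau\in T(B).
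\]
\end{lem}

\begin{proof}
Choose $n>4/\ep$ and put
\[
y=\sum_{i=1}^n[(b-i/n)_+],\qquad y'=\sum_{i=2}^{n+1}[(b-i/n)_+].
\]
Then $y'\ll y\le n[b]$. Since $\tau(b)=\int_0^1d_\tau((b-t)_+)\,dt$, we have $d_\tau(y)\le n\tau(b)$ and $d_\tau(y')\ge n\tau(b)-2$.

By almost divisibility, there is $a\in(B\otimes\cK)_+$ with $(n+1)[a]\le y$ and $y'\le(n+2)[a]$. Almost unperforation gives $a\lesssim b$. Also
\[
\tau(b)-\ep<d_\tau(a)\le\tau(b)\qquad\text{for all }\tau\in T(B).
\]
The continuous functions $\tau\mapsto\tau(f_\delta(a))$ increase to $d_\tau(a)$ as $\delta\to0$. By compactness, some $\delta>0$ has $\tau(f_\delta(a))>\tau(b)-\ep$ for all $\tau$. By \eqref{eR}, choose $x$ with $x^*x=f_{\delta/2}(a)$ and $xx^*\in\Her(b)$. Since $f_{\delta/2}^2\ge f_\delta$, we may take $c=xx^*$.
\end{proof}

\begin{lem}\label{Lproj}
Let $b,e\in B^\infty$ be positive contractions with $eb=b$.

{\rm(1)} There is a projection $p\in B^\infty$ with $ep=p$ and $\wh p=\wh b$.

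{\rm(2)} There is a projection $p\in B^\infty$ with $ep=p$ and $pb=b$.
\end{lem}

\begin{proof}
(1) Lift $b$ and $1-e$ to orthogonal positive contractions $(b_m)$ and $(b_m')$ in $\ell^\infty(B)$. Apply Lemma \ref{Lrank} to $b_m$ and $1/m$ to get $c_m$. Then
\[
\tau(c_m^2)\le\tau(c_m)\le\tau(b_m)<\tau(c_m^2)+1/m\qquad\text{and}\qquad b_m'c_m=0 .
\]
So $(c_m)$ represents the required projection.

(2) We construct increasing projections $P_n$ with $eP_n=P_n$, starting with $P_0=0$. Put $b_n=(1-P_n)b(1-P_n)$. The positive contraction $e-P_n$ acts as a unit on $b_n$. By (1), there is a projection $p_n$ with $(e-P_n)p_n=p_n$ and $\wh{p_n}=\wh{b_n}$. It is orthogonal to $P_n$, and we put $P_{n+1}=P_n+p_n$.

For $\tau\in\cT$, the numbers $\tau(b_n)=\tau(b^{1/2}(1-P_n)b^{1/2})$ decrease with $n$. Hence
\[
(n+1)\tau(b_n)\le\tau(p_0)+\cdots+\tau(p_n)\le1 .
\]
Thus $\|(1-P_n)b\|_2^2\le1/(n+1)$, and the diagonal argument applies.
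\end{proof}

\begin{lem}\label{Lcomp}
Let $p,p'$ be projections in matrix algebras over $B^\infty$. If $\wh p\le\wh{p'}$, then $p$ is equivalent to a subprojection of $p'$. If $\wh p=\wh{p'}$, then $p$ and $p'$ are equivalent.
\end{lem}

\begin{proof}
Replacing $B$ by $M_k(B)$, we may assume that $p,p'\in B^\infty$. Lift them to sequences $(p_m)$ and $(p_m')$ of positive contractions. Let $0<\ep<1/2$. Lemma \ref{Lrank}, applied to $2\ep\cdot1$, gives $r\in B_+$ with $\ep<d_\tau(r)\le2\ep$ for all $\tau\in T(B)$. Uniformly in $\tau\in T(B)$, as $m\to\infty$,
\[
d_\tau(f_{1/2}(p_m))\le\tau(f_{1/4}(p_m))\le\tau(p_m')+o(1)\le d_\tau(f_{1/2}(p_m'))+o(1).
\]
By \eqref{eSC}, $f_{1/2}(p_m)\lesssim f_{1/2}(p_m')\oplus r$ for large $m$. So \eqref{eR} gives $x_m,y_m\in B$ with
\[
x_m^*x_m+y_m^*y_m=f_1(p_m),\qquad x_mx_m^*\in\Her(f_{1/2}(p_m')),\qquad y_my_m^*\in\Her(r).
\]
The contraction $x=(x_m)\in B^\infty$ satisfies $p'x=x$ and $\|p-x^*x\|_2^2\le2\ep$. The diagonal argument gives $v$ with $v^*v=p$ and $p'v=v$. If $\wh p=\wh{p'}$, every limit trace vanishes on $p'-vv^*$, so $vv^*=p'$.
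\end{proof}

\begin{thm}\label{Tstructure}
{\rm(1)} If $p'\in B^\infty$ is a projection and $f\in V$ satisfies $0\le f\le\wh{p'}$, then there is a projection $p\le p'$ with $\wh p=f$.

{\rm(2)} $B^\infty$ has real rank zero and stable rank one.

{\rm(3)} Every unitary of $B^\infty$ is an exponential, and hence lifts to a unitary of $B_\infty$.

{\rm(4)} The map $[p]\mapsto\wh p$ is an isomorphism $K_0(B^\infty)\cong V$, and $K_1(B^\infty)=0$.
\end{thm}

\begin{proof}
(1) Write $f=\wh b$ for a positive contraction $b$. Apply Lemma \ref{Lproj}(1) with $e=1$, and then Lemma \ref{Lcomp}.

(2) Let $h=h_+-h_-$ be self-adjoint and let $\ep>0$. Lemma \ref{Lproj}(2), applied to suitable functions of $h$, gives a projection $p$ with $ph_+=h_+$ and $\|h_-p\|\le\ep$. The self-adjoint element
\[
h_++\ep p-(1-p)(h_-+\ep)(1-p)
\]
is invertible and is within $3\ep$ of $h$. So the real rank is zero. Projections cancel by Lemma \ref{Lcomp}. Together these facts give stable rank one \cite[Theorem III.2.4]{BH}.

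(3) Let $u$ be a unitary, and let $e$ be a projection with $\wh e=1/n$. Then $e$ is full by Lemma \ref{Lcomp}. In stable rank one, $K_1$ is the group of components of the unitary group \cite[Theorem 2.10]{Rie}. So there is a unitary $v\in eB^\infty e$ such that $u(v+1-e)^*$ is homotopic to $1$. By \cite{Lin93}, this product is a norm limit of unitaries $e^{ih}$ with $\|h\|\le\pi$. Since $\|v-e\|_2\le2/\sqrt n$ and $n$ is arbitrary, the diagonal argument shows that $u$ has this form.

(4) This follows from Lemma \ref{Lcomp}, (1) and (3), applied to the algebras $M_k(B)$.
\end{proof}

The next lemma replaces central sequences in what follows.

\begin{lem}\label{Lorth}
Let $F\subset B^\infty$ be a finite dimensional $C^*$-subalgebra containing $1$, let $Y\subset B^\infty$ be finite, and let $\delta>0$. There is a self-adjoint unitary $v\in B^\infty\cap F'$ such that $|\tau(vy)|\le\delta$ for all $y\in Y$ and $\tau\in\cT$.
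\end{lem}

\begin{proof}
Put $C=B^\infty\cap F'$. Averaging $y$ over the unitary group of $F$ does not change $\tau(vy)$ for $v\in C$. So we may assume that $Y\subset C$. Passing to real and imaginary parts, we may assume that $Y=\{y_1,\dots,y_s\}$ consists of self-adjoint elements.

The algebra $C$ is isomorphic to a finite direct sum of corners of $B^\infty$. By Theorem \ref{Tstructure}, it has real rank zero, and each of its projections is the sum of two projections of $C$ with the same traces.

Approximate $y_1$ by a self-adjoint element of $C$ with finite spectrum. In the corner of each spectral projection, do the same with the compression of $y_2$, and continue up to $y_s$. This gives projections $p_i\in C$ with sum $1$, and scalars $\mu_{il}$, such that
\[
\|p_iy_lp_i-\mu_{il}p_i\|\le\delta\qquad\text{for all }i\text{ and }l .
\]
Write $p_i=p_i^++p_i^-$ with $\wh{p_i^+}=\wh{p_i^-}$, and put $v=\sum_i(p_i^+-p_i^-)$. Then
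\[
|\tau(vy_l)|=\Big|\sum_i\tau\big((p_i^+-p_i^-)(p_iy_lp_i-\mu_{il}p_i)\big)\Big|\le\delta\sum_i\tau(p_i)=\delta.\qedhere
\]
\end{proof}

\section{Homomorphisms into the tracial sequence algebra}

In the next three lemmas, $\phi,\psi:A\to B^\infty$ are unital homomorphisms which agree on traces. An \emph{intertwiner} is an element $T\in B^\infty$ with $\phi(a)T=T\psi(a)$ for all $a\in A$. We first find unitaries which intertwine on average.

\begin{lem}\label{Laverage}
Let $\cU\subset A$ be a finite set of unitaries and let $\ep>0$. There are $\lambda_1,\dots,\lambda_N\ge0$ with sum $1$, unitaries $z_k\in B^\infty$, and finite dimensional $C^*$-subalgebras $1\in F_k\subset B^\infty$, with the following property. For any unitaries $v_k\in B^\infty\cap F_k'$, the unitaries $w_k=z_kv_k$ satisfy
\[
\sum_k\lambda_k\|\phi(u)w_k-w_k\psi(u)\|_{2,\tau}^2\le80\ep\qquad\text{for all }u\in\cU,\ \tau\in\cT .
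\]
\end{lem}

\begin{proof}
Apply Theorem \ref{THKW} to $\cU\cup\{1\}$ and $\ep$, and put $h_k=\eta_k(1)$. The elements $\eta_k\alpha(u)$ are contractions. So, in $A$,
\begin{equation}\label{eavg}
\sum_k\lambda_k|\eta_k\alpha(u)-u|^2\le2-2\operatorname{Re}(u^*\eta\alpha(u))\le2\ep,
\qquad
\sum_k\lambda_k(1-h_k)\le1-\eta\alpha(1)\le\ep .
\end{equation}

We replace $\phi\eta_k$ and $\psi\eta_k$ by homomorphisms. Fix $k$, and put $f=f_{1/4}$ and $g=f_{1/2}$. On $[0,1]$ we have
\[
fg=g,\qquad 1-g(t)\le2(1-t),\qquad (f(t)-t)^2\le2(1-t).
\]
We use the functional calculus for order zero maps \cite{WZ}. Let $(e_{il})$ be matrix units for one summand of $F$. By Lemma \ref{Lproj}(1), there is a projection $p\in B^\infty$ with
\[
\phi(f(\eta_k)(e_{11}))\,p=p\qquad\text{and}\qquad\tau(p)=\tau\phi(g(\eta_k)(e_{11}))\ \text{ for all }\tau\in\cT .
\]
Put $s_i=\phi(f(\eta_k)(e_{i1}))$ and $\Phi_k(e_{il})=s_ips_l^*$. Doing this for each summand defines a homomorphism $\Phi_k:F\to B^\infty$ such that
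\[
\Phi_k(x)=\phi(f(\eta_k)(x))\,\Phi_k(1)\qquad\text{and}\qquad\tau(\Phi_k(1))=\tau\phi(g(h_k)).
\]
For a contraction $x\in F$, it follows that
\[
\|\Phi_k(x)-\phi\eta_k(x)\|_{2,\tau}\le\|1-\Phi_k(1)\|_{2,\tau}+\|\phi(f(h_k)-h_k)\|_{2,\tau}\le2\big(2\tau\phi(1-h_k)\big)^{1/2}.
\]
With \eqref{eavg}, this gives
\begin{equation}\label{e20}
\sum_k\lambda_k\|\Phi_k\alpha(u)-\phi(u)\|_{2,\tau}^2\le2(8\ep+2\ep)=20\ep .
\end{equation}

Construct $\Psi_k$ from $\psi$ in the same way. It satisfies the analogue of \eqref{e20}, and it agrees with $\Phi_k$ on traces. Apply Lemma \ref{Lcomp} to the images of the projections $e_{11}$ and to the complements of the images of $1$. This gives a unitary $z_k$ with $\Phi_k=\Ad z_k\circ\Psi_k$. Put $F_k=\Psi_k(F)+\C1$.

Every $w_k$ as in the statement satisfies $\Phi_k(x)w_k=w_k\Psi_k(x)$. Hence
\[
\|\phi(u)w_k-w_k\psi(u)\|_{2,\tau}\le\|\phi(u)-\Phi_k\alpha(u)\|_{2,\tau}+\|\Psi_k\alpha(u)-\psi(u)\|_{2,\tau},
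\]
and the lemma follows from \eqref{e20}.
\end{proof}

Next we combine these unitaries into a single intertwiner.

\begin{lem}\label{Lsum}
Let $Y\subset B^\infty$ be a finite set of contractions and let $L>0$. There is an intertwiner $S$ with $\|S\|\le L/2$ such that, for all $y\in Y$ and $\tau\in\cT$,
\[
|\tau(Sy)|\le7/L^2\qquad\text{and}\qquad|\tau((S^*S-1)y)|\le24/L^2 .
\]
\end{lem}

\begin{proof}
Fix $\cU$ and $\ep$, and take $\lambda_k,z_k,F_k$ from Lemma \ref{Laverage}. We choose self-adjoint unitaries $v_k\in B^\infty\cap F_k'$ one after another, and put
\[
w_k=z_kv_k,\qquad X_0=0,\qquad X_k=X_{k-1}+\lambda_k^{1/2}w_k,\qquad X=X_N .
\]
For $u\in\cU$ and $y\in Y\cup\{1\}$, expand the expressions
\[
\|\phi(u)X_k-X_k\psi(u)\|_{2,\tau}^2,\qquad\tau(X_ky),\qquad\tau(X_k^*X_ky),\qquad\tau((X_k^*X_k)^2)
\]
in $X_{k-1}$ and $w_k$. Each term containing exactly one factor $w_k$ or $w_k^*$ has the form $\tau(v_ky')$. Here $y'$ belongs to a finite set which depends neither on $v_k$ nor on $\tau$. By Lemma \ref{Lorth}, we may choose $v_k$ so that all these terms are as small as we wish, uniformly in $\tau\in\cT$.

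We can therefore arrange that, for all $\tau\in\cT$,
\begin{equation}\label{eX}
\|\phi(u)X-X\psi(u)\|_{2,\tau}^2\le81\ep,\qquad|\tau(Xy)|\le\ep,\qquad|\tau((X^*X-1)y)|\le\ep ,
\end{equation}
and that $\|X_k\|_{2,\tau}^2\le1.01$ for all $k$.

In the expansion of $\tau((X_k^*X_k)^2)$, there are six terms of degree two in $w_k$ and $w_k^*$. Each has modulus at most $\lambda_k\|X_{k-1}\|_{2,\tau}^2$. The four terms of degree three have modulus at most $\lambda_k^{3/2}\|X_{k-1}\|_{2,\tau}$, and the term of degree four is $\lambda_k^2$. Summing over $k$, we can also arrange that
\begin{equation}\label{e4}
\tau((X^*X)^2)\le12\qquad\text{for all }\tau\in\cT .
\end{equation}

Put $S=L^2X(L^2+X^*X)^{-1}$, so that $\|S\|\le L/2$. We have
\[
|X-S|\le L^{-2}|X|^3\qquad\text{and}\qquad0\le X^*X-S^*S\le2L^{-2}(X^*X)^2 .
\]
Since $12^{3/4}<7$, it follows from \eqref{eX} and \eqref{e4} that
\[
|\tau(Sy)|\le7/L^2+\ep\qquad\text{and}\qquad|\tau((S^*S-1)y)|\le24/L^2+\ep .
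\]

Finally, put $G=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$ and $W=\phi(u)\oplus\psi(u)$. Then $S$ is the upper right entry of $L^2(G-iL)^{-1}$, and
\[
[W,L^2(G-iL)^{-1}]=-L^2(G-iL)^{-1}[W,G](G-iL)^{-1}.
\]
The two nonzero entries of $[W,G]$ have the same $2$-norm, and $\|(G-iL)^{-1}\|\le1/L$. Hence $\|\phi(u)S-S\psi(u)\|_2^2\le162\ep$ for $u\in\cU$. Let $\ep\to0$, let $\cU$ exhaust a dense sequence of unitaries of $A$, and apply the diagonal argument.
\end{proof}

\begin{lem}\label{Limprove}
Let $T$ be an intertwiner with $\|T\|\le1$, and let $L\ge2$. There is an intertwiner $T'$ with $\|T'\|\le1$ such that
\[
\tau(1-T'^*T')\le\Gamma_L\big(\tau(1-T^*T)\big)\quad\text{for all }\tau\in\cT,
\]
where $\Gamma_L(t)=t-L^{-2}(t^2-38/L)$.
\end{lem}

\begin{proof}
Put $d=1-T^*T$ and $d'=1-TT^*$. They commute with $\psi(A)$ and $\phi(A)$ respectively. Define unital homomorphisms on the nuclear algebra $C([0,1])\otimes A$ by
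\[
\widetilde\phi(f\otimes a)=f(d')\phi(a),\qquad\widetilde\psi(f\otimes a)=f(d)\psi(a).
\]
These agree on traces. Indeed, $\tau((TT^*)^n\phi(a))=\tau((T^*T)^n\psi(a))$ for $n\ge1$ because $T$ is an intertwiner, and for $n=0$ by hypothesis.

Apply Lemma \ref{Lsum} to $\widetilde\phi$ and $\widetilde\psi$, with $Y=\{dT^*,d^2\}$. We get an intertwiner $S$ for $\phi$ and $\psi$ which also satisfies $Sd=d'S$. Put
\[
T'=T+L^{-1}Sd .
\]
This is again an intertwiner.

To estimate its norm, put $\widetilde T=\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$, define $\widetilde S$ likewise, and put $D=d'\oplus d=1-\widetilde T^2$. Then $D$ commutes with $\widetilde S$, and $\|\widetilde S\|\le L/2$. So
\[
\pm(\widetilde T+L^{-1}\widetilde SD)\le(1-D)^{1/2}+D/2\le1 .
\]
Since $T'$ is an entry of $\widetilde T+L^{-1}\widetilde SD$, we get $\|T'\|\le1$.

For $\tau\in\cT$, we have
\begin{align*}
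\tau(T'^*T')&=\tau(T^*T)+2L^{-1}\operatorname{Re}\tau(SdT^*)+L^{-2}\tau(S^*Sd^2)\\
&\ge\tau(T^*T)-14L^{-3}+L^{-2}\big(\tau(d^2)-24L^{-2}\big)\\
&\ge\tau(T^*T)+L^{-2}\big(\tau(d)^2-38/L\big).\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{Ttracial}
Let $A$ be a unital separable nuclear \CA\ and let $B\in\cP$.

{\rm(1)} Unital homomorphisms $\phi,\psi:A\to B^\infty$ which agree on traces are unitarily equivalent.

{\rm(2)} Let $\gamma:T(B)\to T(A)$ be continuous and affine, and let $\gamma^*:A_{sa}\to\Aff T(B)\subset V$ be the dual map. There is a unital homomorphism $\theta:A\to B^\infty$ with $\wh{\theta(a)}=\gamma^*(a)$ for all $a\in A_{sa}$.
\end{thm}

\begin{proof}
(1) Let $t_0\in[0,1]$ be the infimum of $\sup_{\tau\in\cT}\tau(1-T^*T)$ over all intertwiners $T$ with $\|T\|\le1$. For $L\ge2$, the function $\Gamma_L$ is continuous and increasing on $[0,1]$. So Lemma \ref{Limprove} gives $t_0\le\Gamma_L(t_0)$, that is, $t_0^2\le38/L$. Hence $t_0=0$. The diagonal argument gives an intertwiner $T$ with $T^*T=1$. It is a unitary, since every limit trace vanishes on $1-TT^*$.

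(2) Apply Theorem \ref{THKW} to a finite set $\cU$ of unitaries and $\ep>0$. A trace composed with an order zero map is a trace \cite{WZ}. So each $\gamma(\tau)\circ\eta$ is a positive trace on $F$ of norm at most one. By Theorem \ref{Tstructure}(1) and Lemma \ref{Lcomp}, there is a homomorphism $\sigma:F\to B^\infty$ with $\wh{\sigma(x)}=\gamma^*(\eta(x))$ for $x\in F_{sa}$.

The completely positive contraction $\sigma\alpha$ induces $\gamma^*$ on $\cU$ up to $\ep$. For $u\in\cU$, the Schwarz inequality gives
\[
\wh{\,|\sigma\alpha(u)|^2}=\gamma^*\big(\eta(|\alpha(u)|^2)\big)\ge\gamma^*\big(|\eta\alpha(u)|^2\big)\ge1-2\ep .
\]
Lift these maps to completely positive contractions $A\to\ell^\infty(B)$, and pass to a diagonal sequence as $\ep\to0$ and $\cU$ grows. We obtain a completely positive contraction $\theta:A\to B^\infty$ which induces $\gamma^*$ and sends unitaries to unitaries. Its multiplicative domain is all of $A$, so $\theta$ is a unital homomorphism.
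\end{proof}

\section{Lifting homomorphisms}

The arguments of this section follow \cite{Sch} and \cite{CGSTW}. We give them in full, since $B$ is assumed to be neither simple nor $\cZ$-stable.

\begin{lem}\label{Lsep}
Let $\theta:A\to B^\infty$ be unital and tracially faithful. Every separable subset of $M_2(B_\infty)$ is contained in a separable unital $C^*$-subalgebra $E$ with the following properties, where $I=E\cap M_2(J)$.

{\rm(1)} $I$ is stable and $\Cu(I)$ is almost unperforated.

{\rm(2)} $\theta\oplus0$ is a unitizably full homomorphism from $A$ into $E/I\subset M_2(B^\infty)$.
\end{lem}

\begin{proof}
We first check three properties of the large algebras.

Let $a=(a_m)\in M_2(J)_+$ and $\ep>0$. By \eqref{eSC}, $(a_m-\ep/2)_+\lesssim1-f_\ep(a_m)$ for large $m$. So \eqref{eR} gives $x\in M_2(J)$ with $x^*x=(a-\ep)_+$ and $xx^*\perp x^*x$. For separable algebras, the approximate form of this condition is the criterion for stability in \cite{HR}.

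Next, suppose that $(k+1)[a]\le k[b]$, where $a$ and $b$ are positive matrices over $B_\infty$. Given $\ep>0$, there is $\delta>0$ such that $(k+1)[(a_m-\ep)_+]\le k[(b_m-\delta)_+]$ for large $m$. Hence $(a_m-\ep)_+\lesssim(b_m-\delta)_+$. By \eqref{eR}, there is $x$ with $x^*x=(a-2\ep)_+$ and $f_\delta(b)x=x$. So $a\lesssim b$, and $\Cu(B_\infty)$ is almost unperforated.

Finally, let $a\in A$ be a nonzero positive contraction, and choose $c>0$ with $\wh{\theta(a)}\ge2c$. Apply Lemma \ref{Lproj}(1) to $f_c(\theta(a))$ and $f_{c/2}(\theta(a))$. We get a projection $p$ in the ideal generated by $\theta(a)$ with $\wh p\ge c$. It is full by Lemma \ref{Lcomp}. Hence $\theta\oplus0:A\to M_2(B^\infty)$ is unitizably full.

Now start with a separable unital subalgebra containing the given set and lifts of $(\theta\oplus0)(A)$. Adjoin, for countable dense sets of data, the elements which witness the stability criterion, fullness, and the Cuntz subequivalences that hold in $M_2(B_\infty)$. Repeat this countably many times and let $E$ be the closure of the union. Then $I$ is stable, (2) holds, and $\Cu(E)\to\Cu(B_\infty)$ is an order embedding. So $\Cu(E)$ is almost unperforated, and this property passes to the ideal $I$.
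\end{proof}

\begin{prop}\label{Plift}
Let $\theta:A\to B^\infty$ be unital and tracially faithful.

{\rm(1)} Let $\kappa\in KK(A,B_\infty)$ satisfy $q_*\kappa=[\theta]$ and $\kappa_*[1]=[1]$. Then $\theta$ has a unital lift $\phi:A\to B_\infty$ with $[\phi]=\kappa$.

{\rm(2)} Let $\psi$ be a unital lift of $\theta$, and let $x\in KK(A,J)$ satisfy $x_*[1]=0$. Then there is a unital lift $\phi$ of $\theta$ with $[\phi,\psi]=x$.

{\rm(3)} Unital lifts $\phi,\psi$ of $\theta$ with $[\phi,\psi]=0$ are unitarily equivalent. If $A$ satisfies the UCT, it suffices that $[\phi,\psi]$ be zero on total $K$-theory.
\end{prop}

\begin{proof}
We work with $E$ and $I$ from Lemma \ref{Lsep}. Whenever necessary, we enlarge $E$ so that the classes and the countably many relations in question are realized there. Recall that $E$ is the pullback of $\cM(I)$ and $E/I$ over $\cQ(I)$. So lifts of $\theta\oplus0$ to $E$ correspond to lifts to $\cM(I)$ of the induced map $A\to\cQ(I)$. The latter map is unitizably full.

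Put $e=1\oplus0$. Suppose that $\phi':A\to E$ lifts $\theta\oplus0$ and that $[\phi'(1)]-[e]=0$ in $K_0(J)$. Apply Theorem \ref{TKK}(c) with $\C$ in place of $A$. We find a unitary in $1+I$ which conjugates $\phi'(1)$ close to $e$, and hence a unitary $u\in1+I$ with $u\phi'(1)u^*=e$. Then $\Ad u\circ\phi'=\phi\oplus0$ for a unital lift $\phi$ of $\theta$. This conjugation changes none of the $KK$-classes under consideration.

Part (2) follows from Theorem \ref{TKK}(b) and this remark.

(1) The class of the map $A\to\cQ(I)$ in ${\rm Ext}(A,I)=KK^1(A,I)$ is the image of $[\theta]=q_*\kappa$ under the boundary map. So it is zero. By Theorem \ref{TKK}(a), $\theta\oplus0$ has a lift $\psi':A\to E$. By exactness, $\kappa-[\psi']=j_*x$ for some $x\in KK(A,I)$. Theorem \ref{TKK}(b) gives a lift $\phi'$ with $[\phi',\psi']=x$, so that $[\phi']=\kappa$.

The class $[\phi'(1)]-[e]\in K_0(J)$ has image zero in $K_0(B_\infty)$. Since $K_1(B^\infty)=0$, the class itself is zero, and the remark above applies.

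(3) Theorem \ref{TKK}(c) or (d) gives unitaries $u_n\in1+I$ such that $\Ad u_n\circ(\psi\oplus0)\to\phi\oplus0$ pointwise. They asymptotically commute with $e$. So their compressions by $e$ are asymptotically unitary, and they make $\phi$ and $\psi$ approximately unitarily equivalent in $B_\infty$. Now use \ref{Ndiag}.
\end{proof}

\begin{lem}\label{LK}
{\rm(1)} The map $j_*:\uK(J)\to\uK(B_\infty)$ is injective on every component other than $K_1(J)$. The determinant $\Delta$ identifies its kernel in $K_1(J)$ with $H_\infty$.

{\rm(2)} $H_\infty$ is the group of bounded sequences in $H(B)$ modulo null sequences. In particular, $H(B)\subset H_\infty$.
\end{lem}

\begin{proof}
(1) By Theorem \ref{Tstructure}(4), $K_0(B^\infty)=V$ is a real vector space and $K_1(B^\infty)=0$. So $K_*(B^\infty;\Z/n)=0$ for $n\ge2$. The six-term sequences give the first assertion. They also show that the exponential map $\partial$ identifies $V/\rho(K_0(B_\infty))=H_\infty$ with the kernel in $K_1(J)$.

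If $h$ is a self-adjoint lift of a projection $p$ over $B^\infty$, then $\partial[p]=[e^{2\pi ih}]$ and $\Delta(e^{2\pi ih})=\wh p$. Also, $\Delta$ vanishes on exponentials of elements over $J$. Hence $\Delta$ is inverse to $\partial$.

(2) Projections over $B_\infty$ lift to sequences of projections. So it suffices to show that, if $x_m\in K_0(B)$ and $\|\rho(x_m)\|<k$ for all $m$, then $(\rho(x_m))\in\rho(K_0(B_\infty))$.

Write $x_m=[p]-[p']$. By \eqref{eSC}, $p'\lesssim p\oplus1_k$. So $x_m+k[1]$ is the class of a projection $p_m$. Its traces are less than $2k$, so by \eqref{eSC} we may take $p_m\in M_{2k}(B)$. The class $[(p_m)]-k[1]\in K_0(B_\infty)$ has the required image.
\end{proof}

\begin{thm}\label{Tseq}
Suppose that $A$ satisfies the UCT. Let $\psi:A\to B_\infty$ be unital and tracially faithful. Let $\mathcal S$ be the set of unital homomorphisms $A\to B_\infty$ which agree with $\psi$ on total $K$-theory and on traces.

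{\rm(1)} If $\phi\in\mathcal S$, then $R_{\phi,\psi}$ vanishes on torsion elements. If $R_{\phi,\psi}=0$, then $\phi$ and $\psi$ are unitarily equivalent.

{\rm(2)} Every homomorphism $s:K_1(A)\to H_\infty$ which vanishes on torsion elements equals $R_{\phi,\psi}$ for some $\phi\in\mathcal S$.
\end{thm}

\begin{proof}
(1) By Theorems \ref{Ttracial}(1) and \ref{Tstructure}(3), we may conjugate $\phi$ by a unitary and assume that $q\phi=q\psi$. Let $x\in\Hom_\Lambda(\uK(A),\uK(J))$ be induced by $[\phi,\psi]$. Then $j_*x=0$. By Lemma \ref{LK}(1), all components of $x$ vanish except possibly the one on $K_1(A)$. That component takes values in $H_\infty$ and equals $R_{\phi,\psi}$.

Each torsion element of $K_1(A)$ lies in the image of a Bockstein map from some $K_0(A;\Z/n)$. So $R_{\phi,\psi}$ kills it. If $R_{\phi,\psi}=0$, then $x=0$, and Proposition \ref{Plift}(3) applies.

(2) Regard $s$ as a map into $K_1(J)$, and extend it by zero on the other components of $\uK(A)$. This extension respects the Bockstein maps because $s$ kills torsion. It respects reduction modulo $n$ because $H_\infty$ is divisible. So it is induced by some $x\in KK(A,J)$, and $x_*[1]=0$. Proposition \ref{Plift}(2) gives a unital lift $\phi$ of $q\psi$ with $[\phi,\psi]=x$. Then $\phi\in\mathcal S$ and $R_{\phi,\psi}=s$.
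\end{proof}

\section{Classification of embeddings}

Let $r:\N\to\N$ satisfy $r(m)\to\infty$. The reindexing $(x_m)\mapsto(x_{r(m)})$ defines an endomorphism $r^*$ of $B_\infty$ which fixes $B$. It acts in the same way on $V$ and $H_\infty$. We use the following result.

\begin{thm}[{\cite[Theorem 4.3]{Ga2}}]\label{TGabe}
Let $\phi:A\to B_\infty$ be a homomorphism which is unitarily equivalent to $r^*\phi$ for every such $r$. Then $\phi$ is unitarily equivalent to a homomorphism $A\to B\subset B_\infty$.
\end{thm}

\noindent\textbf{Proof of Theorem \ref{MT}.}

(1) The three invariants do not change under approximate unitary equivalence. Conversely, if they agree, then $\phi$ and $\psi$ are unitarily equivalent in $B_\infty$, by Theorem \ref{Tseq}(1). Lifting the unitary to a sequence of unitaries of $B$ proves (1).

(2) Take $\theta:A\to B^\infty$ from Theorem \ref{Ttracial}(2). It is tracially faithful, since $T(B)$ is compact and each $\gamma(\tau)$ is faithful. Lift $\kappa$ to $KK(A,B)$, and let $\widetilde\kappa$ be the image of this lift in $KK(A,B_\infty)$.

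By the UCT and Theorem \ref{Tstructure}(4), $KK(A,B^\infty)=\Hom(K_0(A),V)$. The compatibility of $\kappa$ and $\gamma$ therefore says that $q_*\widetilde\kappa=[\theta]$. By Proposition \ref{Plift}(1), there is a unital lift $\phi_0:A\to B_\infty$ of $\theta$ with $[\phi_0]=\widetilde\kappa$. For every $r$, the maps $r^*\phi_0$ and $\phi_0$ agree on total $K$-theory and on traces, because these invariants come from $B$.

It remains to adjust the determinants. The pairs $(u,v)\in U(A)\times U(B)$ with $\kappa[u]=[v]$ form a group, and
\[
D(u,v)=\Delta(\phi_0(u)v^*)\in H_\infty
\]
is a homomorphism on this group. If $[u]=0$, then $u$ and $v$ are products of exponentials, and $D(u,v)\in H(B)$. So $D$ induces a homomorphism
\[
\overline D:K_1(A)\to H_\infty/H(B).
\]
Moreover,
\begin{equation}\label{eD}
R_{r^*\phi_0,\phi_0}([u])=r^*D(u,v)-D(u,v).
\end{equation}

Suppose that $[u]$ is a torsion element. By Theorem \ref{Tseq}(1) and \eqref{eD}, $D(u,v)$ is fixed by every $r^*$. A sequence in $H(B)$ representing it, as in Lemma \ref{LK}(2), is then a Cauchy sequence. So $D(u,v)\in H(B)$. Thus $\overline D$ kills torsion.

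The group $H(B)$ is divisible, so it is a direct summand of $H_\infty$. Hence $\overline D$ lifts to a homomorphism $s:K_1(A)\to H_\infty$ which kills torsion. Theorem \ref{Tseq}(2) gives $\phi:A\to B_\infty$ which agrees with $\phi_0$ on total $K$-theory and on traces, and has $R_{\phi,\phi_0}=-s$. Then
\[
\Delta(\phi(u)v^*)=D(u,v)-s([u])\in H(B)
\]
for all pairs $(u,v)$. As in \eqref{eD}, it follows that $R_{r^*\phi,\phi}=0$ for every $r$.

By Theorems \ref{Tseq}(1) and \ref{TGabe}, $\phi$ is unitarily equivalent to a unital homomorphism $\psi:A\to B$. This map induces $\gamma$, so it is full. It induces $\kappa$ because $\uK(B)\to\uK(B_\infty)$ is injective. Indeed, an equivalence or a homotopy over $B_\infty$ gives one over $B$ in all large coordinates.

(3) By Theorem \ref{Tseq}(1) and Lemma \ref{LK}(2), $R_{\phi,\psi}$ kills torsion. Conversely, let $s:K_1(A)\to H(B)$ kill torsion. Theorem \ref{Tseq}(2) gives $\phi_1:A\to B_\infty$ which agrees with $\psi$ on total $K$-theory and on traces, and has $R_{\phi_1,\psi}=s$. Then
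\[
R_{r^*\phi_1,\phi_1}=r^*s-s=0\qquad\text{for every }r .
\]
As in (2), $\phi_1$ is unitarily equivalent to a homomorphism $\phi:A\to B$ inducing $\kappa$ and $\gamma$, and $R_{\phi,\psi}=s$.\qed

\bigskip

\noindent\textbf{Proof of Theorem \ref{MT2}.}

Let $i:A\to A\otimes\cZ$ be the first factor embedding. It is a $KK$-equivalence \cite{JS}. Let $\tau_{\cZ}$ be the trace of $\cZ$. Theorem \ref{Ttracial}(2) gives a unital homomorphism $\theta:A\otimes\cZ\to B^\infty$ inducing $\tau\mapsto(\tau\circ\phi)\otimes\tau_{\cZ}$. These traces are faithful, so $\theta$ is tracially faithful. By Theorem \ref{Ttracial}(1), we may assume that $\theta i=q\phi$.

Choose $\kappa\in KK(A\otimes\cZ,B_\infty)$ with $i^*\kappa=[\phi]$. Then $q_*\kappa=[\theta]$, because $i^*$ is injective. By Proposition \ref{Plift}(1), $\theta$ has a unital lift $\Phi_0$.

Choose $x\in KK(A\otimes\cZ,J)$ with $i^*x=[\phi,\Phi_0i]$. Then $x_*[1]=0$, since both maps are unital. Proposition \ref{Plift}(2) gives a unital lift $\Phi$ of $\theta$ with $[\Phi,\Phi_0]=x$. Hence $[\Phi i,\phi]=0$. By Proposition \ref{Plift}(3), we may conjugate $\Phi$ by a unitary so that $\Phi i=\phi$. The restriction of $\Phi$ to $1\otimes\cZ$ is the required map.\qed

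\bigskip

\noindent\textbf{Proof of Corollary \ref{CM}.}

Quasitraces on $B$ are traces, by exactness \cite{Haa}. If (1) holds, then $B$ is pure by \cite{Th}. So $M_k(B)\in\cP$, and (2) follows from Theorem \ref{MT}.

Assume (2). Let $a,b\in M_k(B)$ be positive contractions with $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$, and let $\ep>0$. It suffices to show that $(a-\ep)_+\lesssim b$.

The function $\tau\mapsto d_\tau(b)-\tau(f_\ep(a))$ is lower semicontinuous and strictly positive, so it is bounded away from zero. By \cite[Lemma 3.3]{Lin}, there are orthogonal nonzero positive contractions $b_0,b_1\in\Her(b)$ with $d_\tau((a-\ep)_+)<d_\tau(b_1)$ for all $\tau$. Choose $c\in\Her(b_0)_+$ with spectrum $[0,1]$, and put
\[
h=\big((a-\ep)_+\oplus c\big)\oplus\big(-(b_1+c)\big)\in M_{3k}(B).
\]
Then $h$ has spectrum $[-1,1]$, and $d_\tau(h_+)<d_\tau(h_-)$ for all $\tau$. Let $\phi:C([-1,1])\to M_{3k}(B)$ be the corresponding embedding.

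By \cite[Theorem 4.5]{JS}, after tensoring with $\cZ$, there is a unital separable simple nuclear $\cZ$-stable algebra $C$ satisfying the UCT, with $K_0(C)=\Z[1]$, $K_1(C)=0$ and $T(C)\cong T(B)$. Hypothesis (2) gives a unital homomorphism $\Phi:C\to M_{3k}(B)$ inducing this identification of traces.

Since $C\in\cP$, Theorem \ref{MT} gives a unital embedding $\iota:C([-1,1])\to C$ such that $\Phi\iota$ and $\phi$ agree on traces. They also agree on total $K$-theory, and $K_1(C([-1,1]))=0$. By hypothesis (2), they are approximately unitarily equivalent.

Let $t$ be the identity function on $[-1,1]$. Strict comparison in $C$ gives $\iota(t_+)\lesssim\iota(t_-)$. Hence $h_+\lesssim h_-$, and therefore $(a-\ep)_+\lesssim b_1+c\lesssim b$.\qed

\begin{exm}
Let $B=C_r^*(\mathbb F_n)$ with $2\le n<\infty$. It has a unique trace $\tau$, and $K_0(B)=\Z[1]$ and $K_1(B)=\Z^n$ \cite{PV}. So $H(B)=\mathbb R/\Z$.

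Take $A=C(\mathbb T^2)$ in Theorem \ref{MT}, and consider commuting pairs of unitaries in $B$ whose joint distribution under $\tau$ is Haar measure. Up to simultaneous approximate unitary equivalence, such a pair is determined by two classes in $\Z^n$ and, relative to a fixed pair with these classes, by two determinants in $\mathbb R/\Z$. All values occur. In particular, any two of the free generators have the same $K_1$-classes as a commuting pair.
\end{exm}

Linearity of the traces is essential in Lemma \ref{Lsum}, and the hypothesis on quotients is essential in Lemma \ref{Lsep}. We close with a question. Is there a version of Theorem \ref{MT} for every unital pure \CA\ $B$, in which quasitraces take the place of traces and $B$ may have quotients without quasitraces?

\end{document}
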